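\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\begin{document}

\title[Realizing homology classes and Hilbert's tenth problem]{Realizing homology classes by submanifolds and Hilbert's tenth problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Thom reduced the question whether a homology class of a closed manifold is represented by a submanifold to a lifting problem. We determine how hard this problem is, for integral and for mod $2$ classes, in every dimension and codimension. Up to an explicit critical dimension it is decidable. Above that dimension it is equivalent to Hilbert's tenth problem over the rationals. This first happens in dimension $17$ for integral classes and in dimension $25$ for mod $2$ classes. We also find non-realizable classes that are unobstructed at every prime, and prove that no algorithm decides whether an immersion is bordant to an embedding.
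\end{abstract}

\maketitle

\section{Introduction}

Steenrod's problem, recorded in $1949$ in \cite{Eilenberg}, asks which homology classes are images of fundamental classes of closed manifolds. Thom \cite{Thom} approached it through a finer question: which homology classes of a closed smooth manifold $M^n$ are represented by submanifolds? Let $\Lambda$ be $\Z$ or $\Z_2=\Z/2$. In the first case manifolds and submanifolds are oriented and $T=MSO(k)$; in the second case $T=MO(k)$. Let $U\in H^k(T;\Lambda)$ be the Thom class. Thom proved that $\alpha\in H^k(M;\Lambda)$ is dual to a closed submanifold exactly when $\alpha=f^*U$ for some map $f:M\to T$. Such a map always exists if $k=1$, or if $k=2$ and $\Lambda=\Z$.

In the other codimensions there are obstructions. The first were found by Thom, and Bohr, Hanke and Kotschick \cite{BHK} gave an integral example in the least possible dimension, $n=10$. Grant and Sz\H ucs \cite{GS} found mod $2$ classes that are not realized even by immersions. Grant, Sz\H ucs and Terpai \cite{GST} showed that immersions do suffice if $(M,\alpha)$ may be changed by a cobordism. Crowley and Grant \cite{CG} exhibited classes realized by immersions but not by embeddings, and twisted coefficients are treated in \cite{GJS}. Each of the examples in \cite{BHK,GS,CG} is detected at a single prime. One would like to know whether such obstructions give a complete answer to Thom's question, or at least whether there is an effective procedure that does.

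\par\smallskip
{\sc Definition:} Fix $\Lambda$, $n$ and $k$. A \emph{pair} $(M,\alpha)$ consists of a closed smooth $n$-manifold and a class $\alpha\in H^k(M;\Lambda)$. It is \emph{realizable} if $\alpha$ is dual to an embedded closed submanifold. It is \emph{realizable at the prime $p$} if the image of $\alpha$ in $H^k(M;\Lambda\otimes\hat\Z_p)$ is induced from $U$ by a map of $M$ into the $p$-completion of $T$.

\par\smallskip
{\sc Remark:} As the input or output of an algorithm, a pair is given by a smooth triangulation and a simplicial cocycle. By Thom's criterion these determine the answer. Our algorithms are allowed to depend on $\Lambda$, $n$ and $k$.

\par\smallskip
{\sc Definition:} The \emph{critical dimension} is
$$
n_0=\begin{cases}
16 & \text{if } \Lambda=\Z \text{ and } k=3,\\
2k+8 & \text{if } \Lambda=\Z \text{ and } k\ge4 \text{ is even},\\
2k+12 & \text{if } \Lambda=\Z \text{ and } k\ge5 \text{ is odd},\\
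4k+8 & \text{if } \Lambda=\Z_2 \text{ and } k\ge4 \text{ is even},\\
\infty & \text{in all other cases.}
\end{cases}
$$

Our main result (Theorems \ref{thm:upper} and \ref{thm:lower}) is the following dichotomy. \emph{If $n\le n_0$, realizability is decidable. If $n>n_0$, it is equivalent to Hilbert's tenth problem over $\Q$}, that is, to deciding whether a polynomial with integer coefficients has a rational zero. Equivalence means that every instance of either problem can be converted effectively into an instance of the other with the same answer. So for $n>n_0$ Thom's question is undecidable if and only if Hilbert's tenth problem over $\Q$ is. We make no assumption about the latter. We also show that the obstructions at the primes are complete for $n<n_0$ and incomplete for $n>n_0$. Finally, if an oriented bordism class is prescribed in place of a homology class, the problem becomes undecidable unconditionally (Theorem \ref{thm:bordism}).

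The encoding of Diophantine equations by Whitehead products is due to \v Cadek, Kr\v c\'al, Matou\v sek, Vok\v r\'\i nek and Wagner \cite{CKMVW}, who proved that extendability of maps is undecidable. Manin \cite{Manin} determined the targets for which this happens and proved decidability for targets that are rational H-spaces; our decidability statement for $n<n_0$ is close to his. Manin and Weinberger \cite{MW} studied the immersibility and embeddability of a given manifold in Euclidean space. In these works the undecidable problems come from equations over $\Z$. In Thom's problem nothing is prescribed except $\alpha$, so the Pontryagin classes of the normal bundle can be rescaled, while Steenrod operations prevent them from vanishing. This is why rational points appear.

\section{Realization by embeddings as a Diophantine problem}\label{sec:upper}

\begin{thm}\label{thm:upper}
Fix $\Lambda$, $n$ and $k$.
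\begin{enumerate}[(a)]
\item There is an algorithm that assigns to each pair a polynomial with integer coefficients, which has a rational zero if and only if the pair is realizable.
\item If $n\le n_0$, there is an algorithm that decides whether a pair is realizable.
\item If $n<n_0$, a pair that is realizable at every prime is realizable.
\end{enumerate}
\end{thm}

We may assume that $2\le k\le n$, so that $T$ is simply connected. We first describe $T$ rationally, and then describe maps into $T$ by polynomial equations. We write $A(X)$ for Sullivan's algebra of rational polynomial forms on a simplicial set $X$ \cite{Sullivan}, and $\cM$ for the subalgebra of the minimal model of $T$ generated in degrees at most $n$.

The space $T$ is the mapping cone of $BSO(k-1)\to BSO(k)$ or of $BO(k-1)\to BO(k)$. Let $p_I$ run over the monomials in the Pontryagin classes $p_i$ with $i<k/2$, and let $e$ be the Euler class. In the unoriented case $e$ and the integral Thom class are twisted, but their product is an ordinary integral class, which we denote by $eU$.

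\par\smallskip
(E) \emph{Let $k$ be even.} The map of classifying spaces induces a surjection of polynomial algebras in rational cohomology. Hence $T$ is formal, and $\widetilde H^*(T;\Q)$ is the kernel of this surjection. Put $x_0=U$ if $\Lambda=\Z$ and $x_0=eU$ if $\Lambda=\Z_2$. The kernel has the basis $x_0^jp_I$ with $j\ge1$, so the cohomology ring is generated by the classes $x_0p_I$. For $k=2$ it is free. For $k\ge4$ put $x_i=x_0p_1^i$. The first relation is $x_1^2=x_0x_2$, of degree $n_0$, and there is no other below degree $n_0+4$. Thus all generators of the minimal model of degree at most $n_0$ are closed, except for one generator $v$ of degree $n_0-1$ with
$$dv=x_1^2-x_0x_2.$$

(O) \emph{Let $k$ be odd.} If $\Lambda=\Z_2$, then $T$ is rationally trivial. If $\Lambda=\Z$, the map $T\to\Sigma BSO(k-1)$ is surjective in rational cohomology. Hence $T$ is rationally a bouquet of odd-dimensional spheres, one for each class $p_IU$. The generators of its minimal model are dual to basic Whitehead products. Let $\iota$ and $\sigma_1$ be the spheres of dimensions $k$ and $k+4$, with dual generators $x_0$ and $x_1$. For each sphere $\sigma\ne\iota$ the products $\sigma,[\iota,\sigma],[\iota,[\iota,\sigma]],\dots$ give a string of generators. The first of them is closed, and the differential of each later one is $x_0$ times its predecessor.

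Since $[\sigma_1,\sigma_1]=0$ rationally, the lowest of the remaining products are $[\sigma_1,[\iota,\sigma_1]]$, of dimension $3k+6$, and the products of $\sigma_1$ with the at most two spheres of dimension $k+8$, of dimension $2k+11$. Now $n_0-1=\min(3k+6,2k+11)$, and all generators have odd degree. So there are at most three further generators of degree at most $n_0$. They have degree $n_0-1$, and their differentials are among
$$x_1y,\qquad x_1x_2,\qquad x_1x_2',$$
where $dy=x_0x_1$, and $x_2,x_2'$ are dual to the spheres of dimension $k+8$.
\par\smallskip

We call the generators with these displayed differentials \emph{exceptional}.

In all cases $T$ is formal. Give $H^*(T;\Q)$ a second multiplicative grading, by \emph{weights}. If $\Lambda=\Z$, the weight of $x_0^jp_I$ is the degree of $p_I$. If $\Lambda=\Z_2$, the weight of a class is its degree. By formality, $\cM$ inherits a grading by nonnegative weights which is preserved by $d$. Its part $\cM_0$ of weight zero is the free algebra on $x_0$ if $\Lambda=\Z$, and is $\Q$ if $\Lambda=\Z_2$.

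We turn to the polynomial equations; compare \cite{Ekedahl}. Approximate $T$ through dimension $n+1$ by a finite simplicial set with trivial $1$-skeleton, and let $G$ be its Kan loop group. By Curtis's theorem \cite{Curtis}, the connectivity of the terms $\gamma_cG$ of the lower central series tends to infinity. So for large $c$ the simplicial group $N=G/\gamma_cG$ has a classifying complex $\overline WN$ with the same $n$-type as $T$.

Each $N_q$ is a finitely generated free nilpotent group. In Mal'cev coordinates adapted to the lower central series it becomes a set $\Z^{r_q}$, and the group operations and simplicial operators become integer-valued polynomials with rational coefficients. Let $R$ be a subring of $\Q$, a ring $\hat\Z_p$, or a commutative $\Q$-algebra. The same polynomials define a simplicial group $N(R)$, and we put
$$\cT(R)=\overline WN(R).$$
For $R\subset\Q$ and $R=\hat\Z_p$ the group $N_q(R)$ is the localization, respectively the $p$-completion, of $N_q$. Hence $\cT(R)$ is the localization or the $p$-completion of $\cT(\Z)$, see \cite{BK}. For a $\Q$-algebra $R$ we have $N(R)=\exp(\mathfrak n\otimes R)$, where $\mathfrak n$ is a simplicial Lie algebra of finite dimension in each degree.

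Order the vertices of $M$, and let $\cV(R)$ be the set of simplicial maps $M\to\cT(R)$. This is the set of solutions in $R$ of a finite system of polynomial equations, which can be written down from the triangulation. Since $\cT(R)$ is a Kan complex, every homotopy class contains a point of $\cV(R)$.

The class $U$ is given by a homomorphism $G\to K(\Lambda,k-1)$, and this factors through the abelianization of $N$. Therefore $f^*U$ is represented by a cochain $u(f)$ which is a linear function, with integer coefficients, of the coordinates of $f$. Choose an integral cochain $a$ representing $\alpha$. Let $m$ be the exponent of the torsion subgroup of $H^k(M;\Z)$ if $\Lambda=\Z$, and let $m=2$ if $\Lambda=\Z_2$. A torsion class divisible by $m$ is zero. So for $R\subset\Q$ or $R=\hat\Z_p$, a point $f\in\cV(R)$ pulls $U$ back to the image of $\alpha$ if and only if
\begin{enumerate}[(R1)]
\item $u(f)-a$ is a coboundary over $R\otimes\Q$ (required only if $\Lambda=\Z$), and
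\item $u(f)-a$ is a coboundary modulo $m$.
\end{enumerate}
We then say that $f$ \emph{realizes $\alpha$ over $R$}. The pair is realizable exactly when $\alpha$ is realized over $\Z$.

The next lemma is Sullivan's theory with parameters. Statements of this kind are known from the theory of affine homotopy types \cite{Toen}.

\begin{lem}\label{lem:sullivan}
For a $\Q$-algebra $R$ let $\cS(R)$ be the Kan complex with $q$-simplices $\Hom(\cM,A(\Delta^q)\otimes R)$. There are maps $\cT(R)\to\cS(R)$, natural in $R$, which induce bijections
$$[X,\cT(R)]\cong[X,\cS(R)]=[\cM,A(X)\otimes R]$$
for all finite complexes $X$ of dimension at most $n$. If $\Lambda=\Z$, the class of $u(f)$ corresponds to the class of the image of $x_0$.
\end{lem}

\begin{proof}
For a unipotent algebraic group over $\Q$, the polynomial cochains on the bar construction compute the rational cohomology of the group of rational points. Indeed, for the additive group both cohomologies are exterior algebras on one generator, and the general case follows from the Hochschild--Serre spectral sequences of central extensions. By the Eilenberg--Zilber theorem the same holds for the diagonal of the degreewise bar construction of $N(\Q)$. It then holds for $\cT(\Q)$, which is a deformation retract of this diagonal by formulas natural in the simplicial group \cite{SThomas}.

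Let $\mathcal A\subset A(\cT(\Q))$ consist of the forms whose value on a $q$-simplex is, for each $q$, a polynomial function of the coordinates of the simplex. The simplicial de Rham theorem is proved by natural chain homotopies \cite{Dupont}, so it identifies the cohomology of $\mathcal A$ with that of the polynomial cochains. Thus $\mathcal A\subset A(\cT(\Q))$ is a quasi-isomorphism, and we may take the model map $\cM\to A(\cT(\Q))$ to have values in $\mathcal A$. Evaluating polynomials in $R$ gives natural maps $\cT(R)\to\cS(R)$.

Both spaces are simply connected, and $\cS(R)$ has no homotopy above dimension $n$. For $2\le j\le n$ the map on $\pi_j$ is an additive map
$$\pi_{j-1}(\mathfrak n)\otimes R\to\pi_j(T)\otimes R,$$
natural in $R$. It is therefore given by additive polynomials over $\Q$, and so it is linear. It is bijective for $R=\Q$, hence for all $R$. This gives the bijections. Finally, $u$ and the integral of $x_0$ are polynomial cocycles representing $U$, so they differ by the coboundary of a polynomial cochain.
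\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}(a)]
For a finite set $S$ of primes let $\Z_{(S)}$ be the ring of fractions with denominators prime to $S$. We show that there is a set $S$, depending only on $\Lambda$, $n$ and $k$, such that a class realized over $\Z_{(S)}$ is realized over $\Z$. The use of weights to clear denominators follows \cite{BMSS}.

If $\Lambda=\Z_2$, let $S=\{2\}$ and let $f_0$ be the constant map. If $\Lambda=\Z$, choose a finite $n$-dimensional complex $K'$ with an $n$-connected map to $K(\Z,k)$. Consider the homomorphism $\cM\to\cM_0\to A(K')$ that kills positive weights and sends $x_0$ to a representative of the fundamental class. By Lemma \ref{lem:sullivan} it corresponds to a simplicial map $s:K'\to\cT(\Q)$. Let $S$ be the set of primes in the denominators of the coordinates of $s$. As $H^k(K';\Z)$ is torsion free, $s$ realizes the fundamental class over $\Z[1/S]$. Factor $\alpha$ through $K'$ and compose with $s$ to get $f_0$. In both cases $f_0\in\cV(\Z[1/S])$ realizes $\alpha$ over $\Z[1/S]$.

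Suppose that $f_1$ realizes $\alpha$ over $\Z_{(S)}$, and let $\varphi:\cM\to A(M)$ correspond to it. Define a homomorphism
$$\varphi_t:\cM\to A(M)\otimes\Q[t],\qquad \varphi_t(x)=t^w\varphi(x)\quad\text{for $x$ of weight $w$}.$$
By Lemma \ref{lem:sullivan} it corresponds to a point $F\in\cV(\Q[t])$ with $F(1)\simeq f_1$ and $F(0)\simeq f_0$ as maps to $\cT(\Q)$. Evaluation at $0$ and $1$ is a surjection $N(\Q[t])\to N(\Q)\times N(\Q)$, so it induces a Kan fibration of classifying complexes. Lifting the two homotopies, we arrange that $F(0)=f_0$ and $F(1)=f_1$.

Let $D$ be a common denominator of the coefficients of $F$. Write $mD=m'm''$, where all prime factors of $m'$ and none of those of $m''$ lie in $S$. Choose an integer $t$ with $t\equiv1\pmod{m'}$ and $t\equiv0\pmod{m''}$. The coordinates of $F(t)-f_1$ lie in $m\Z_{(S)}$, and those of $F(t)-f_0$ lie in $m\Z[1/S]$. Hence $F(t)$ is an integral point and satisfies (R2). It satisfies (R1) because $x_0$ has weight zero when $\Lambda=\Z$. So $\alpha$ is realized over $\Z$.

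Realizability is thus equivalent to the solvability of an explicit polynomial system in $\Z_{(S)}$. For each prime $p$, the subset $\Z_{(p)}\subset\Q$ is a projection of the set of rational solutions of a polynomial system; this goes back to J.~Robinson \cite{Robinson}, see \cite{Koenigsmann}. We obtain an equivalent system over $\Q$. The sum of the squares of its equations, with denominators cleared, is the required polynomial.
\end{proof}

For part (b) we need to solve the equations that occur in the critical dimension. Call a system over $\Q$ \emph{simple} if its unknowns fall into three groups $w,w',w''$ and it has the form
$$q(w)=0,\qquad B'(w,w')=0,\qquad B''(w,w'')=0,$$
where $q$ is a quadratic form and $B',B''$ are bilinear. Any of the forms may be zero.

\begin{lem}\label{lem:simple}
It is decidable whether a simple system has an integer solution in a given residue class modulo a given integer $\mu\ge2$.
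\end{lem}

\begin{proof}
The equations are homogeneous, and denominators prime to $\mu$ can be cleared by a factor congruent to $1$ modulo $\mu$. So it suffices to look for a rational solution that is $p$-integral and lies in the given class for each prime $p\mid\mu$.

We cover the rational solutions by finitely many computable subvarieties, each isomorphic over $\Q$ to a Zariski open subset of an affine space. First specify which of the linear forms $B'(w,\cdot)$ and $B''(w,\cdot)$ vanish, and restrict $w$ to the corresponding linear subspace. By the Hasse--Minkowski theorem we can decide whether $q$ has a rational zero there outside its radical. If not, its rational zeros form a linear subspace. Otherwise $q=w_1w_2+q_1(w_3,\dots)$ in suitable coordinates. On the part $w_1\ne0$ we solve for $w_2$, and on the hyperplane $w_1=0$ we repeat the argument. Lastly, for each of the two linear forms that is not to vanish, pass to the open sets where one of its coefficients is nonzero and solve for the corresponding unknown.

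Each of these subvarieties satisfies weak approximation. So it has a rational point of the required kind if and only if it has a $p$-adic point in the given class for each $p\mid\mu$. This can be tested, because the first order theory of the valued field $\Q_p$ is decidable \cite{AK}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}(b) and (c)]
We may assume that $M$ is connected. Let $\cV_\alpha$ be the affine scheme over $\Q$ defined by the equations of $\cV$ and the linear condition (R1). We claim that \emph{$\cV_\alpha$ is a retract of the scheme $\cQ$ defined by some simple system, and that $\cQ$ is an affine space if $n<n_0$.}

For a $\Q$-algebra $R$ let $\mathcal H(R)$ be the set of homomorphisms $\varphi:\cM\to A(M)\otimes R$. If $\Lambda=\Z$, we require in addition that $\varphi(x_0)$ be a fixed closed form $\omega$ representing $\alpha$. Restriction to $\cM_0$ is a Kan fibration on $\cS(R)$. So by Lemma \ref{lem:sullivan}, the sets $\mathcal H(R)$ and $\cV_\alpha(R)$ represent the same homotopy classes.

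By (E) and (O), the unprescribed values of $\varphi$ on non-exceptional generators are subject only to homogeneous linear equations. For an exceptional generator $v$ the $n_0$-form $\varphi(dv)$ must be exact. Since $\dim H^{n_0}(M;\Q)\le1$, this is at most one scalar equation, and it is vacuous if $n<n_0$. Once a linear right inverse of $d$ is chosen on exact forms, the choice of $\varphi(v)$ amounts to the free choice of a closed form.

In case (O) the scalar equations form a simple system, because the linear equations do not mix the strings of different spheres. In case (E) with $\Lambda=\Z_2$ there is at most one equation, and it is a quadratic form. In case (E) with $\Lambda=\Z$ the equation is $\int_M\varphi(x_1)^2=\int_M\omega\,\varphi(x_2)$. Either its right side vanishes identically, or we can eliminate it by solving for one coordinate of $\varphi(x_2)$. So in all cases $\mathcal H(R)$ is, naturally in $R$, the set of solutions in $E\otimes R$ of a simple system on a rational vector space $E$, possibly of infinite dimension.

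Take for $R$ the coordinate ring of $\cV_\alpha$. The universal point of $\cV_\alpha(R)$ corresponds to an element of $\mathcal H(R)$. This element lies in $E_0\otimes R$ for some finite-dimensional $E_0\subset E$, which we choose compatibly with the three groups of unknowns. The simple system defines a scheme $\cQ\subset E_0$, and we have obtained a morphism $i:\cV_\alpha\to\cQ$. In the same way the universal point of $\cQ$ gives a morphism $r:\cQ\to\cV_\alpha$. By naturality, $ri$ and the identity are homotopic when regarded as maps $M\to\cT(R)$.

Maps $M\to\overline WN(R)$ are the same as twisting functions $\tau:M_q\to N_{q-1}(R)$. The maps homotopic to $\tau$ are exactly those of the form
$$(\theta\cdot\tau)(x)=\theta(d_0x)\,\tau(x)\,(d_0\theta(x))^{-1},$$
where $\theta:M_q\to N_q(R)$ is any family of functions commuting with the degeneracies and with the faces other than $d_0$ \cite[\S\S20--21]{May}. These conditions are linear in $\log\theta$, so the families $\theta$ are the $R$-points of a finite-dimensional affine space $\Theta$. Consequently the morphism $\cQ\times\Theta\to\cV_\alpha$, $(z,\theta)\mapsto\theta\cdot r(z)$, has a section. Replacing $\cQ$ by $\cQ\times\Theta$ proves the claim.

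The algorithm first searches through all simple systems $\cQ$ and all polynomial maps $i,r$ over $\Q$ until it finds morphisms $i:\cV_\alpha\to\cQ$ and $r:\cQ\to\cV_\alpha$ with $ri=\mathrm{id}$. Each trial is an ideal membership test, and the search ends by the claim. Let $D$ be a common denominator of the coefficients of $i$. As $\cQ$ is a cone, $\alpha$ is realized over $\Z$ if and only if $\cQ$ has an integral point $z$ such that $r(z/D)$ is integral and satisfies (R2). These conditions depend only on the residue class of $z$ modulo a computable integer $\mu$. Lemma \ref{lem:simple} now gives (b).

If $n<n_0$ and $f_p$ realizes $\alpha$ over $\hat\Z_p$, then $D\,i(f_p)$ satisfies the $p$-primary part of these congruence conditions. Since $\cQ$ is an affine space, the Chinese remainder theorem provides an integral point satisfying all of them. This gives (c).
\end{proof}

{\sc Remark:} A class is realized by an immersion exactly when it is induced from $U$ by a map into $\Gamma T=\Omega^\infty S^\infty T$, see \cite{Wells,GS,CG}. The minimal model of $\Gamma T$ has zero differential. So the proof above shows that (b) and (c) hold for immersions in all dimensions.

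\section{Non-realizability for arithmetic reasons}\label{sec:lower}

\begin{thm}\label{thm:lower}
Let $n>n_0$. There is an algorithm that assigns to each polynomial $F$ with integer coefficients a pair $(M^n,\alpha)$ which is realizable if and only if $F$ has a rational zero. Moreover, there is a pair that is realizable at every prime but is not realizable. All these pairs are null-cobordant, and their classes are realized by immersions.
\end{thm}

The manifolds will be built around a fixed piece, which supplies the constant terms of the equations. From now on $k\ge3$.

\par\smallskip
{\sc Definition:} Let $d,d'>k$ and $n>d+d'$. An \emph{anchor} consists of a compact oriented $n$-manifold $P$, a map $g:P\to T$, disjoint embedded spheres $\sigma,\sigma'\subset\partial P$ of dimensions $d,d'$ with trivial normal bundles, and homomorphisms $\lambda:\pi_d(T)\to\Q$ and $\lambda':\pi_{d'}(T)\to\Q$ such that
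\begin{equation}\label{eq:star}
\sum_s[\xi_s,\xi_s']=0\quad\Longrightarrow\quad\sum_s\lambda(\xi_s)\lambda'(\xi'_s)=0
\end{equation}
for all finite families $\xi_s\in\pi_d(T)$, $\xi_s'\in\pi_{d'}(T)$. The anchor is \emph{rigid} if $\lambda(f\sigma)\ne0$ and $\lambda'(f\sigma')\ne0$ for every $f:P\to T$ with $f^*U=g^*U$.

\begin{lem}\label{lem:anchor}
If $n>n_0$, a rigid anchor exists.
\end{lem}

\begin{proof}
We use the following dimensions and integral classes $A\in H^d(T)$, $A'\in H^{d'}(T)$. In each row $d+d'=n_0$.
$$
\begin{array}{c|c|l|c|c|c|c}
 &\Lambda&k&d&d'&A&A'\\ \hline
1&\Z&\text{even}&k+4&k+4&p_1U&A\\
2&\Z_2&\text{even}&2k+4&2k+4&p_1eU&A\\
3&\Z&\text{odd, }\ge7&k+4&k+8&p_1U&(p_1^2-2p_2)U\\
4&\Z&3,\ 5&k+4&2k+3&p_1U&\text{none}
\end{array}
$$
Each of these classes is determined by $U$ modulo a prime. Indeed, by the formulas of Wu and Thom \cite{MS},
\begin{equation}\label{eq:wu}
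\begin{gathered}
p_1U\equiv\mathcal P^1U \pmod 3,\qquad (p_1^2-2p_2)U\equiv\mathcal P^1U\pmod 5,\\
p_1eU\equiv w_2^2w_kU=(Sq^2U)^2\pmod 2.
\end{gathered}
\end{equation}

Each of them also takes the value $1$ on an integral homology class which has a nonzero spherical multiple. For the first two classes, take the top class of the Thom space of the Hopf bundle plus a trivial bundle of rank $k-2$, over $\CP^2$ and $\CP^4$ respectively. These Thom spaces are suspensions, hence rationally bouquets of spheres. For $p_1eU$, take the top class of the Thom space of the sum of the $k/2$ Hopf bundles over $(\CP^1)^{k/2-1}\times\CP^3$. The space $MO(k)$ is rationally $(2k-1)$-connected and $2k+4\le4k-1$, so the rational Hurewicz theorem applies.

Let $b=d'$ in rows 1--3 and $b=d$ in row 4, and let $X$ be the $b$-skeleton of $T$, a finite $(k-1)$-connected complex. The homology classes just chosen for $A$ and $A'$ lift to classes $z$ and $z'$ of $X$. These still have nonzero spherical multiples, because the kernel of $H_b(X)\to H_b(T)$ consists of spherical classes. Let $\sigma\in\pi_d(X)$ and, in rows 1--3, $\sigma'\in\pi_{d'}(X)$ represent such multiples.

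We use two embedding theorems. If $b\le n_0-3$, a $(2b-n_0+1)$-connected map from a finite $b$-complex to an $n_0$-manifold is homotopic to a homotopy equivalence onto a compact submanifold of codimension $0$ \cite{Wall}. If $2n_0>3(j+1)$, a $(2j-n_0+1)$-connected map of $S^j$ to an $n_0$-manifold is homotopic to an embedding, and all embeddings $S^j\subset\R^{n_0}$ are isotopic \cite{Haefliger}. The number $2b-n_0+1$ is $1$ in rows 1 and 2, it is $5\le k-1$ in row 3, and it is negative in row 4. Also $b\le n_0-3$ and $2n_0>3(b+1)$ in all rows.

Thus $X$ is homotopy equivalent to a compact $P_0\subset\R^{n_0}$ of codimension $0$. In $P_0$ each of the chosen homotopy classes contains an embedded sphere, and the normal bundle is trivial because the sphere is unknotted in $\R^{n_0}$.

In row 4 put $\sigma'=[\iota,\sigma]$, where $\iota$ generates $\pi_k(P_0)$. This class also contains an embedded sphere with trivial normal bundle. To see this, remove an open disc from $S^k\times S^d$. By Hirsch's theorem the rest immerses in $P_0$ with trivial normal bundle, in the homotopy class $\iota\vee\sigma$. Since $2d<n_0$, a generic such immersion embeds a small regular neighbourhood of $S^k\vee S^d$. The boundary of this neighbourhood is the sphere we need.

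Let $P=P_0\times D^{n-n_0}$, and let $g$ be the composition $P\simeq X\subset T$. Place $\sigma$ and $\sigma'$ in two different copies of $P_0$ in $\partial P$. Let $\lambda$ be evaluation of $A$. If $f^*U=g^*U$, then \eqref{eq:wu} shows that $\langle f^*A,z\rangle\equiv1$ modulo a prime. Hence $\lambda(f\sigma)\ne0$.

In rows 1--3 let $\lambda'$ be evaluation of $A'$. Then $\lambda'(f\sigma')\ne0$ for the same reason. If $\sum_s[\xi_s,\xi'_s]=0$, the maps $\xi_s,\xi_s'$ extend to a map $h:C\to T$, where $C$ is a connected sum of copies of $S^d\times S^{d'}$. In the ring $H^*(T;\Z)$ the product $AA'$ is a multiple of $U$, or of $eU$ in row 2, and $C$ has no cohomology in the degree of that class. So $\langle h^*(AA'),[C]\rangle=0$. This number is $\sum_s\lambda(\xi_s)\lambda'(\xi_s')$ in row 3, and twice that sum in rows 1 and 2. This proves \eqref{eq:star}.

In row 4 use the rational projection of $T$ onto $S^k\vee S^{k+4}$ given by (O). In dimensions $d$ and $d'$ the rational homotopy groups of this bouquet are spanned by $\sigma_1$ and $[\iota,\sigma_1]$ respectively. Up to a nonzero factor, $\lambda$ is the coefficient of $\sigma_1$. Let $\lambda'$ be the coefficient of $[\iota,\sigma_1]$. Then \eqref{eq:star} holds because $[\sigma_1,[\iota,\sigma_1]]\ne0$. If $f^*U=g^*U$, then $f\iota=g\iota$, so $\lambda'(f\sigma')$ is a nonzero multiple of $\lambda(f\sigma)$.
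\end{proof}

\begin{lem}\label{lem:glue}
Fix an anchor. From a finite system $\Sigma$ of equations of degree at most $2$ with integer coefficients, one can construct effectively a compact oriented $n$-manifold $W\supset P$ such that $H^k(W;\Lambda)\to H^k(P;\Lambda)$ is an isomorphism and the following hold.
\begin{enumerate}[(i)]
\item If $\Sigma$ has an integer solution, then $g$ extends over $W$.
\item If $f:W\to T$ has $\lambda(f\sigma)\ne0$ and $\lambda'(f\sigma')\ne0$, then $\Sigma$ has a solution with all coordinates in $\lambda(f\sigma)^{-1}\lambda(\pi_d(T))\subset\Q$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $z_1,\dots,z_r$ be the unknowns and put $z_0=1$. Write each equation as $B(z,z)=0$, where $B(x,y)$ is an integral bilinear form in new unknowns $x_0,\dots,x_r$ and $y_0,\dots,y_r$. Add the forms $x_0y_i-x_iy_0$ for $1\le i\le r$, and call the resulting list $B_1,B_2,\dots$. A solution $z$ of $\Sigma$ gives the common zero $x=y=z$ of the $B_l$. Conversely, a common zero with $x_0y_0\ne0$ gives the solution $z=x/x_0=y/y_0$.

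Write $B_l$ as a sum of terms $\pm x_iy_j$, with repetitions. Let $C_l$ be the connected sum of copies of $\pm(S^d\times S^{d'})$, one for each term. Label the two factor spheres of that copy by $x_i$ and $y_j$. We build $W$ from these pieces:
\begin{itemize}
\item the anchor $P$, with $\sigma$ labelled $x_0$ and $\sigma'$ labelled $y_0$;
\item for each $i\ge1$, the manifolds $S^d\times D^{n-d}$ and $S^{d'}\times D^{n-d'}$, with boundary spheres $S^d\times\mathrm{pt}$ and $S^{d'}\times\mathrm{pt}$ labelled $x_i$ and $y_i$;
\item for each $l$, the manifold $C_l\times D^{n-d-d'}$.
\end{itemize}
Since $n>d+d'$, the boundary of the last piece contains two disjoint copies of $C_l$. Place the spheres labelled by an $x_i$ in one copy and those labelled by a $y_j$ in the other. Then they are all disjoint and have trivial normal bundles.

For each of these spheres, take a new parallel copy of the sphere with the same label in a piece of the first two kinds. Identify the tubular neighbourhoods of the two spheres in the boundaries. Reflecting a normal coordinate where necessary, we get an oriented manifold $W$. It can be cut into copies of finitely many standard blocks, triangulated compatibly once and for all, so the construction is effective.

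The gluing regions and the pieces other than $P$ have no cohomology in degrees $k-1$ and $k$. So $H^k(W;\Lambda)\cong H^k(P;\Lambda)$ by the Mayer--Vietoris sequence.

The top cell of $C_l$ is attached by the signed sum of the Whitehead products of its pairs of factor spheres. Given an integer solution $z$, map all spheres labelled $x_i$ by $z_i\cdot g\sigma$ and all spheres labelled $y_j$ by $z_j\cdot g\sigma'$. The obstruction to extending over $C_l$ is
$$B_l(z,z)\,[g\sigma,g\sigma']=0.$$
The maps of the pieces agree up to homotopy on the gluing regions, so they combine to an extension of $g$. This proves (i).

Given $f$ as in (ii), all spheres with the same label have homotopic images. Let $x_i$ and $y_j$ be the values of $\lambda$ and $\lambda'$ on these images. Since $f$ is defined on $C_l$, condition \eqref{eq:star} gives $B_l(x,y)=0$. So $x/x_0$ solves $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
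Given $F(t_1,\dots,t_r)$, consider the equations
$$s_0^{\deg F}F(s_1/s_0,\dots,s_r/s_0)=0,\qquad s_0=1+c_1^2+c_2^2+c_3^2+c_4^2.$$
If $F$ has a rational zero, they have an \emph{integer} solution, by the four squares theorem. If they have a \emph{rational} solution, then $s_0\ne0$ and $F$ has a rational zero. Introducing new unknowns for monomials gives a system $\Sigma$ of degree at most $2$ with the same two properties.

Construct $W$ from $\Sigma$ and a rigid anchor, and let $\alpha_W$ be the class that extends $g^*U$. If $F$ has a rational zero, Lemma \ref{lem:glue}(i) shows that $\alpha_W$ is induced from $U$. If $\alpha_W=f^*U$, then rigidity and Lemma \ref{lem:glue}(ii) give a rational solution of $\Sigma$, hence a rational zero of $F$.

Let $M=\partial(W\times[0,1])$, and let $\alpha$ be the pullback of $\alpha_W$ under the projection. The pair $(M,\alpha)$ is null-cobordant. Since $W$ is a retract of $M$, the class $\alpha$ is induced from $U$ if and only if $\alpha_W$ is. This proves the first statement.

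The proof of Lemma \ref{lem:glue}(i) works for any simply connected target. In $\Gamma T$ all Whitehead products vanish, so $P\to T\to\Gamma T$ extends over $W$ whatever the system is. Hence $\alpha$ is realized by an immersion. In the $p$-completion of $T$ the Whitehead product is $\hat\Z_p$-bilinear, so a solution of $\Sigma$ in $\hat\Z_p$ makes the pair realizable at $p$. Now take for $\Sigma$ the single equation $1+z_1^2+z_2^2+z_3^2+z_4^2=0$. It is solvable in every $\hat\Z_p$ and not in $\Q$, which proves the second statement.
\end{proof}

{\sc Remark:} For $n\ge n_0+2$ the manifolds can be made simply connected. Construct $W$ in dimension $n-1$, kill the fundamental group of $W\times[0,1]$ by attaching $2$-handles, and take the double. The handles change neither $H^k$ nor the set of classes induced from $U$.

\section{Undecidability of realization for bordism classes}\label{sec:bordism}

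Suppose that a class is already realized by a map, and we ask for an embedding in the same oriented bordism class. The direct images of the normal Pontryagin classes are now prescribed. The rescaling of Section \ref{sec:upper} is no longer available, and integer points take the place of rational ones.

\begin{thm}\label{thm:bordism}
Let $k\ge3$ and $n\ge6k+30$. There is no algorithm that decides whether an immersion $V^{n-k}\to M^n$ of closed oriented manifolds, given by a simplicial approximation, is bordant to an embedding. This holds both for bordism of maps into $M$ and for bordism of immersions into $M$.
\end{thm}

\begin{proof}
Let $\Lambda=\Z$. There is a surjection
$$\rho:\pi_{>k}(T)\otimes\Q\to\pi_*(S^{k+4}\vee S^{k+8})\otimes\Q$$
that preserves Whitehead products and factors through the Hurewicz homomorphism in dimensions $k+4$ and $k+8$. For odd $k$ this follows from (O). For even $k$, by (E), the ring $H^*(T;\Q)$ is free over $\Q[U]$, and its quotient by $U$ has trivial products. So the homotopy fibre of $U:T\to K(\Z,k)$ is rationally a bouquet of spheres, one for each $p_IU$ with $p_I\ne1$, and we project onto two of them. The rational Hurewicz homomorphism of $T$ is injective in the two dimensions concerned, because the generators of the minimal model in those degrees are closed.

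Let $X$ be the $(k+8)$-skeleton of $T$. Choose $\sigma_1\in\pi_{k+4}(X)$ and $\sigma_2\in\pi_{k+8}(X)$ with nonzero images under $\rho$. Put
$$\sigma=[\sigma_1,\sigma_2],\qquad\sigma'=[\sigma_1,\sigma],\qquad d=2k+11,\qquad d'=3k+14.$$
The rational homotopy of $S^{k+4}\vee S^{k+8}$ is a free graded Lie algebra. Its parts of dimensions $d$ and $d'$ are lines spanned by the images of $\sigma$ and $\sigma'$, and the product of these images is nonzero. The coefficients with respect to these images define $\lambda$ and $\lambda'$ satisfying \eqref{eq:star}.

Let $P=P_0\times[0,1]$, where $P_0$ is a regular neighbourhood of $X$ in $\R^{n-1}$, and let $g$ be the map $P\simeq X\subset T$. As $n-1>2d'$, general position gives disjoint embedded spheres $\sigma,\sigma'\subset\partial P$ with trivial normal bundles. This is an anchor with $\lambda(g\sigma)=\lambda'(g\sigma')=1$. Choose a positive integer $D$ with $\lambda(\pi_d(T))\subset\frac1D\Z$.

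Given a polynomial $F(t_1,\dots,t_r)$, rewrite $F=0$ as a system $\Sigma$ of degree at most $2$ by introducing unknowns for monomials, including all the $t_i^D$. A rational number whose $D$th power lies in $\frac1D\Z$ is an integer. So $\Sigma$ has a solution in $\frac1D\Z$ only if $F$ has an integer zero, and in that case it has an integer solution. Construct $W$ by Lemma \ref{lem:glue}, and let $M$ be its double.

Turn $T\to\Gamma T$ into a fibration; its fibre $\Phi$ is simply connected. The Whitehead products $g\sigma$ and $g\sigma'$ vanish in $\Gamma T$. So we can deform $g$, once and for all, to map neighbourhoods of $\sigma$ and $\sigma'$ into $\Phi$, and perform all gluings to $P$ inside these neighbourhoods. Extend $P\to\Gamma T$ by the constant map to $\xi:W\to\Gamma T$. The composition $M\to W\to\Gamma T$ determines a bordism class of immersions. It contains an immersion $j:V\to M$ whose image lies in the double of $P$, away from the gluing regions, and which does not depend on $F$. Hence a simplicial approximation of $j$ can be produced effectively.

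If $F$ has an integer zero, the extension in Lemma \ref{lem:glue}(i) can be carried out inside $\Phi$. It lifts $\xi$ to $T$, so $j$ is bordant to an embedding as an immersion, and therefore also as a map.

Conversely, suppose that $j$ is bordant as a map to an embedding, with Pontryagin--Thom map $f:M\to T$. The classes $j_!\,p_I(\nu_j)$ are bordism invariants, so they equal $f^*(p_IU)$ rationally. Their restrictions to $P$ are the classes $g^*(p_IU)$. The $p_IU$ generate the ring $H^*(T;\Q)$, so $f|_P$ and $g$ agree in rational homology. It follows that $\rho(f\sigma_i)=\rho(g\sigma_i)$ for $i=1,2$, and hence $\lambda(f\sigma)=\lambda'(f\sigma')=1$. By Lemma \ref{lem:glue}(ii), $\Sigma$ has a solution in $\frac1D\Z$, so $F$ has an integer zero.

An algorithm for either kind of bordism would therefore decide whether a polynomial has an integer zero. By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Matiyasevich} this is impossible.
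\end{proof}

\end{document}
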